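\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title{Near-optimal $t$-wise independence of substitution--permutation
networks beyond the S-box size}
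\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds a substitution--permutation network with secret random
S-boxes needs before its outputs on $t$ inputs look like those of a uniformly
random permutation. For S-boxes on $b$ bits, counting keys shows that $t/2^b$
rounds are necessary, while the upper bound of Liu, Pelecanos, Tessaro and
Vaikuntanathan applies only to $t<2^{b/2}$. We prove that for every MDS mixing
layer on $n$ bits and every $t$ up to the full codebook,
$O(n(1+t/2^b)\log(nt/\eps))$ rounds give error $\eps$, even against adaptive
forward and inverse queries. The counting bound is therefore correct up to a
factor $O(n^2)$. The proof bounds the expected log-likelihood ratio by the
entropy gained under a family of commuting permutations, which we call signed
three-cycles.

\medskip
\noindent\textit{Keywords:} Block cipher; Limited independence; Mixing time;
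Random permutation; Relative entropy.
\end{abstract}

\section{Introduction}

The statistical security of a block cipher is a hypothesis testing problem. An
observer sees the values of an unknown permutation at $t$ points, and must
decide whether the permutation is uniformly random or was produced by the
cipher with a random key.

Many ciphers, including AES, are substitution--permutation networks. Fix
integers $b\ge3$ and $k\ge2$, and put
\[
F=\F_2^b,\qquad q=2^b,\qquad V=F^k,\qquad n=kb,\qquad N=2^n .
\]
The $k$ factors of $V$ are called boxes. The group $\cS=\Sym(F)^k$ acts on $V$
by applying one permutation, called an S-box, in each box. The mixing layer is
a fixed invertible $\F_2$-linear map $A$ of $V$, which we view as a $k\times k$
array of $b\times b$ blocks $A_{ji}$. The $r$-round network with random S-boxes
is
\[
\Pi_r=(S_rA)\cdots(S_2A)(S_1A),
\]
where $S_1,\dots,S_r$ are independent and uniform in $\cS$. Two kinds of mixing
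layer are of particular interest.
\begin{itemize}
\item The layer is \emph{MDS} if all its square block submatrices are
invertible. Equivalently, for $x\neq0$ the vectors $x$ and $Ax$ together have
at least $k+1$ nonzero boxes. In this case $A^{-1}$ and the transpose of $A$
are MDS as well.
\item The layer is of \emph{AES type} if $k=m^2$, the boxes form an $m\times m$
array, and $A=\sM\sR$. Here $\sR$ rotates the $i$-th row by $i$ places, and
$\sM$ applies a fixed MDS map of $F^m$ to each column.
\end{itemize}
Let $\Omega_t$ be the set of ordered $t$-tuples of distinct points of $V$, and
let $u_t$ be the uniform law on it. For a fixed $x\in\Omega_t$, the observer
sees $Y\in\Omega_t$ and tests
\begin{equation}\label{eq:test}
H_0:\ Y\sim u_t\qquad\text{vs.}\qquad H_1:\ Y=\Pi_r x .
\end{equation}
Write $d_t(r)$ for the maximum over $x$ of the total variation distance between
the two hypotheses. The network is $\eps$-approximately $t$-wise independent
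if $d_t(r)\le\eps$. The problem is to find how many rounds this takes.

Liu, Tessaro and Vaikuntanathan \cite{LTV} began the study of $t$-wise
independence of these networks. They proved pairwise independence for concrete
S-boxes with independent round keys, and Beyne, Leander and Sch\"utt \cite{BLS}
sharpened the pairwise bounds for AES-like ciphers. The work closest to ours is
that of Liu, Pelecanos, Tessaro and Vaikuntanathan \cite{LPTV}. For random
S-boxes and an MDS layer, they showed that $O(\min\{k,\log t\})$ rounds give
error $2^{-\Theta(n)}$ for $t$ almost as large as $\sqrt q$. The security
proofs for related networks by Miles and Viola \cite{MV} and by Cogliati et al.\
\cite{CDK} also require fewer than $q$ queries. These results leave open what
happens when $t$ exceeds the size $q$ of an S-box. In that range, different
inputs must pass through the same S-box entry in every round, so collisions can
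no longer be treated as rare.

Large $t$ is better understood for random circuits of three-bit gates
\cite{Gow,BH,GHP,GHKO}. In particular, Chen et al.\ \cite{CHH} proved a
spectral gap for such circuits that does not depend on $t$. The mixing bound
that follows from a spectral gap carries the factor $\log|\Omega_t|\asymp nt$,
so even a constant gap would give only $O(nt)$ rounds in \eqref{eq:test}. One
round, however, uses about $nq$ random bits, and counting rules out only
$r<t/q$.

\subsection{Main contributions}

\begin{enumerate}[(1)]
\item For every MDS layer and every $t\le N-2$, we show that the number of
rounds needed for error $\eps$ lies between $t/q$ and
$Cn(1+t/q)\log(nt/\eps)$, with $C$ absolute. The upper bound also holds against
adaptive queries to $\Pi_r$ and $\Pi_r^{-1}$. If $\eps$ is fixed and $k$ is at
most polynomial in $b$, the answer is thus $(1+t/2^b)\,b^{O(1)}$. We know of no
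earlier upper bound for these networks that grows at the rate $t/q$.
\item For more general linear layers, we reduce the problem for $t$ inputs to
the problem for three inputs, at an additive cost of $t/q$ and with the same
overhead factor. For layers of AES type this attains the rate $t/q$ up to
$t=q^m/4$.
\end{enumerate}

We follow the relative entropy of the outputs from round to round. The main
step shows that if one round adds little entropy, then a much larger abelian
group adds at most about $t/q$ times as much. That group is large enough to
move a constant fraction of the $t$ points independently. It is built from
about $t/q$ commuting subgroups, using the fact that the $\pm1$-valued
characters of $\F_2^d$ span all functions with values in $\F_3$.

Several ingredients have precedents. Kassabov \cite{Kas} used direct powers of
a group acting in parallel to construct expanders, and Barrington \cite{Bar}
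used products in a small alternating group to compute controlled gates. Our
lower bound on the entropy gain follows Morris's approach to the Thorp shuffle
\cite{Mor}. To pass from $7N/8$ points to the full codebook we adapt the
eight-block argument of \cite{OAI}.

\subsection{Organization}

Section \ref{sec:results} sets up the entropy comparison, defines signed
three-cycles and states the theorems. Section \ref{sec:cycles} bounds the
entropy gained under signed three-cycles from above and below. The theorems are
proved in Section \ref{sec:proofs}, and the comparison inequalities in the
appendix. Throughout, $C$ denotes an absolute constant that may change from
line to line, and $b_0$ is a sufficiently large absolute constant.

\section{Main results}\label{sec:results}

\subsection{Preliminaries}

\paragraph{Entropy gain.}
Write $\sH$ for Shannon entropy. For a law $\mu$ on $\Omega_t$, the expected
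log-likelihood ratio against $u_t$ is
\[
D(\mu)=\KL(\mu\|u_t)=\log|\Omega_t|-\sH(\mu).
\]
Let a finite group $G$ act on a finite set $\Omega$. We identify each $g\in G$
with its permutation matrix on $\ell^2(\Omega)$, and write
$P_G=|G|^{-1}\sum_g g$ for the orthogonal projection onto the invariant
functions. The \emph{entropy gain} of a law $\mu$ under $G$ is
\[
\Delta_G(\mu)=\sH(P_G\mu)-\sH(\mu)=\KL(\mu\|P_G\mu).
\]
The second equality holds because $P_G\mu$ is constant on each orbit and gives
it the same mass as $\mu$ does.

\begin{prop}[Comparison of entropy gains]\label{prop:compare}
The following hold for every law $\mu$ on $\Omega$.
\begin{enumerate}[(i)]
\item If $G\le G'\le\Sym(\Omega)$, then $\Delta_G(\mu)\le\Delta_{G'}(\mu)$.
Also $\Delta_{hGh^{-1}}(h\mu)=\Delta_G(\mu)$ for $h\in\Sym(\Omega)$.
\item If $G,G'\le\Sym(\Omega)$ commute elementwise, then
$\Delta_{GG'}(\mu)\le\Delta_G(\mu)+\Delta_{G'}(\mu)$.
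\item Let a finite group $\Gamma$ be generated by subgroups $\Gamma_1$ and
$\Gamma_2$. If a finite direct power $\Gamma^J$ acts on $\Omega$, then
\[
\Delta_{\Gamma^J}(\mu)\le 4|\Gamma|^2(2+\log|\Gamma|)
\big(\Delta_{\Gamma_1^J}(\mu)+\Delta_{\Gamma_2^J}(\mu)\big).
\]
\end{enumerate}
\end{prop}

\begin{remark}
What matters in (iii) is that the constant does not depend on $J$. The proof
combines comparison by word length \cite{DSC} with the usual tensorization of
entropy inequalities of Brascamp--Lieb type; see \cite{LCCV}.
\end{remark}

\paragraph{Controlled gates.}
Fix one block row of $A$, say the first. Split $F=U\oplus U'$, where
$U=\F_2^3$ consists of the first three bits, and define
\[
\ell(x)=(Ax)_1=(\lambda(x),z(x))\in U\oplus U',\qquad
w(v)=A^{-1}(v,0,\dots,0)\quad(v\in F).
\]
Then $\ell\circ w$ is the identity of $F$. A \emph{control} is a map on $V$
that is invariant under translation by $w(U)$; for example, $z$ is a control.
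A control $g:V\to\Sym(U)$ defines the permutation
\[
[g]:\ x\longmapsto x+w\big(\lambda(x)+g(x)(\lambda(x))\big).
\]
In the coordinates $Ax$, this applies $g(x)$ to the first three bits and leaves
the others unchanged. In particular $[g][g']=[gg']$. For a control $\kappa$ and
a subgroup $G\le\Sym(U)$, let $G[\kappa]$ be the group of all $[g]$ in which
$g$ is a $G$-valued function of $\kappa$. Note that
\begin{equation}\label{eq:base}
\Sym(U)[z]\le \cS':=A^{-1}\cS A .
\end{equation}

\paragraph{Signed three-cycles.}
Let $I$ be a set of $m\ge1$ indices $i$ for which $A_{1i}$ is invertible. For
an MDS layer we take $m=k$. Let $\Psi$ be the space of linear functionals
$\psi(x)=\sum_{i\in I}\psi_i(x_i)$ that vanish on $w(F)$. Its dimension is at
least $(m-1)b$. For each $0\le d\le(m-1)b$ fix a subspace $\Psi_d\subseteq\Psi$
of dimension $d$. Fix also a three-cycle $\rho\in\Sym(U)$.

\begin{definition}[Signed three-cycles]
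For $\psi\in\Psi$ and $a:U'\to\F_3$, we call the gate
$\big[\rho^{\,a(z)(-1)^{\psi}}\big]$ a signed three-cycle. The group generated
by those with $\psi\in\Psi_d$ is denoted by $Z_d$.
\end{definition}

Let $y:V\to\F_2^d$ list a basis of $\Psi_d$. The Walsh--Hadamard matrix of
order $2^d$ squares to $2^d$ times the identity, so it is invertible over
$\F_3$. Every $\F_3$-valued function of $(z,y)$ therefore has the form
$\sum_{\psi\in\Psi_d}a_\psi(z)(-1)^\psi$, and
\begin{equation}\label{eq:span}
Z_d=\langle\rho\rangle[z,y].
\end{equation}
The map $(\lambda,z,y)$ is onto $\F_2^{b+d}$, because $y$ is onto and vanishes
on $w(F)$. Hence $[\rho]$ moves exactly
\[
M_d=3N/2^{b+d}
\]
points in each fibre of $(z,y)$, and $3N/8$ points in all.

\begin{definition}
A random permutation $\pi$ of $V$ is \emph{nearly $3$-uniform} if
$0.98\le|\Omega_3|\,\Prob(\pi x=x')\le1.02$ for all $x,x'\in\Omega_3$.
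\end{definition}

\subsection{Statement of theorems}

\begin{theorem}\label{thm:mds}
There is an absolute constant $C$ with the following property. Let $b\ge3$ and
$k\ge2$, let $A$ be MDS, and let $1\le t\le N-2$ and $0<\eps\le1/2$.
\begin{enumerate}
\item We have $d_t(r)\le\eps$ whenever
\begin{equation}\label{eq:rounds}
r\ \ge\ C\,n\Big(1+\frac tq\Big)\log\frac{nt}{\eps}.
\end{equation}
\item Under \eqref{eq:rounds}, $\Prob(\Pi_rx=x')\ge(1-\eps)/|\Omega_t|$ for all
$x,x'\in\Omega_t$. Consequently, no algorithm making $t$ adaptive forward and
inverse queries distinguishes $\Pi_r$ from a uniform permutation with advantage
greater than $\eps$.
\item If $d_t(r)\le1/2$, then $r\ge t/q$.
\end{enumerate}
\end{theorem}

The range of $t$ is the largest possible, since $\Pi_r$ is always even. Indeed,
a permutation of one box repeats each of its cycles $q^{k-1}$ times on $V$, and
$A$ lies in the perfect group $\mathrm{GL}_n(\F_2)$. For $t=N-2$, the theorem
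says that $\Pi_r$ is close to uniform on $\Alt(V)$ after $O(n^2N/q)$ rounds.

The second theorem does not assume that the layer is MDS.

\begin{theorem}\label{thm:general}
Let $b\ge3$, and let $A$ be an invertible linear layer with a block row that
contains $m\ge1$ invertible blocks. Suppose that $\Pi_L$ is nearly $3$-uniform.
Assume that $t\le q^m/4$, or that $m=k$ and $t\le7N/8$. Then for
$0<\eps\le1/2$ we have $d_t(r)\le\eps$ whenever
\[
r\ \ge\ C\,n\Big(L+\frac tq\Big)\log\frac{nt}{\eps}.
\]
\end{theorem}

\paragraph{Layers of AES type.}
Each block row of such a layer contains $m$ invertible blocks, and we shall
show that one can take $L=O(m)$.

\begin{cor}\label{cor:aes}
Let $A$ be of AES type, with $b\ge b_0$. If $t\le q^m/4$ and $0<\eps\le1/2$,
then $d_t(r)\le\eps$ whenever $r\ge Cn(m+t/q)\log(nt/\eps)$.
\end{cor}

\begin{remark}
We do not determine whether the factor $n\log(nt)$ in \eqref{eq:rounds} can be
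removed, nor whether Corollary \ref{cor:aes} extends to all $t$. In the range
of $t$ covered by \cite{LPTV}, their bound is better than \eqref{eq:rounds}.
Our constants are large, so the results give no numerical guarantee at the
parameters of AES itself.
\end{remark}

\section{Entropy gain of signed three-cycles}\label{sec:cycles}

The first part of the next proposition compares $Z_d$ with one round of the
network. The second part shows that a random conjugate of $Z_d$ removes a
fraction of order $1/n$ of the relative entropy.

\begin{prop}[Signed three-cycles]\label{prop:cycles}
Let $0\le d\le(m-1)b$ and $1\le t\le N$, and let $\mu$ be a law on $\Omega_t$.
\begin{enumerate}[(i)]
\item If $\mu$ is $\cS$-invariant, then
$\Delta_{Z_d}(\mu)\le C\,2^d\,\Delta_{\cS'}(\mu)$.
\item If $\pi$ is nearly $3$-uniform and
\begin{equation}\label{eq:room}
t\le 7N/8,\qquad (t-1)(M_d-2)\le0.9\,(N-2),
\end{equation}
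then $D(\mu)\le C\,n\,\E_\pi\,\Delta_{\pi^{-1}Z_d\pi}(\mu)$.
\end{enumerate}
\end{prop}

\subsection{Preliminaries}

We need a standard comparison between entropy and variance.

\begin{lemma}\label{lem:var}
Let $G$ act on $\Omega$ with orbits of size at most $o$. For a law $\mu$ on
$\Omega$ and $f=\sqrt\mu$,
\[
\|f-P_Gf\|^2\le\Delta_G(\mu)\le(2+\log o)\,\|f-P_Gf\|^2 .
\]
\end{lemma}

\begin{proof}
Relative entropy dominates squared Hellinger distance, so
$\Delta_G(\mu)\ge\|f-\sqrt{P_G\mu}\|^2$. This gives the lower bound, since
$P_Gf$ is the invariant function closest to $f$.

For the upper bound, work on one orbit with its uniform probability measure,
and write $\Ent(g)=\E\, g\log(g/\E g)$. Rothaus's inequality \cite{Rot} states
that $\Ent(f^2)\le\Ent((f-\E f)^2)+2\Var(f)$. Any $g\ge0$ satisfies
$g\le o\,\E g$, so the first term is at most $\log(o)\Var(f)$. Multiply by the
size of the orbit and sum over orbits.
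\end{proof}

Say that a group $G\le\Sym(V)$ has \emph{cost at most $K$} if
$\Delta_G(\mu)\le K\Delta_{\cS'}(\mu)$ for every $\cS$-invariant law $\mu$ on
$\Omega_t$. By Proposition \ref{prop:compare}, cost does not increase on
passing to a subgroup, is unchanged under conjugation by $\cS$, and is
subadditive over products of commuting groups. By \eqref{eq:base}, the group
$\Sym(U)[z]$ has cost at most $1$.

For an involution $\sigma\in\Sym(U)$ and a linear functional $\theta$ on $V$
that vanishes on $w(F)$, put
\[
T(\sigma,\theta)=\big\{[\sigma^{\,a(z)\theta}]\ :\ a:U'\to\F_2\big\}.
\]

\begin{lemma}\label{lem:one}
If $\sigma\ne1$ and $T(\sigma,\theta)$ has cost at most $K$, then
$\Alt(U)[z,\theta]$ has cost at most $C(1+K)$.
\end{lemma}

\begin{proof}
In $\Sym(U)\times\Sym(U)$, let $\Gamma_1$ be the diagonal, let
$\Gamma_2=\langle(1,\sigma)\rangle$, and let $\Gamma$ be the group they
generate. Every nontrivial normal subgroup of $\Sym(8)$ contains $\Alt(8)$.
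Hence $\Gamma$ contains $1\times\Alt(U)$, and therefore
$\Alt(U)\times\Alt(U)$.

Let an element $(g_0(z),g_1(z))_{z\in U'}$ of $\Gamma^{U'}$ act on $V$ as the
gate with control $x\mapsto g_{\theta(x)}(z(x))$. The images of
$\Gamma_1^{U'}$ and $\Gamma_2^{U'}$ are $\Sym(U)[z]$ and $T(\sigma,\theta)$,
and the image of $\Gamma^{U'}$ contains $\Alt(U)[z,\theta]$. Apply Proposition
\ref{prop:compare}(iii), with $|\Gamma|\le(8!)^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cycles}}

\paragraph{Proof of part (i).}
The group $Z_d$ is the product of the $2^d$ commuting groups
$\langle\rho\rangle[z,\psi]$ with $\psi\in\Psi_d$. So it is enough to show that
$\Alt(U)[z,\psi]$ has cost at most $C$ for each $\psi\in\Psi$. Fix such a
$\psi$.

\subparagraph{Step 1 (Splitting the functional).}
For $i\in I$, each of the two functionals
\[
u\mapsto\psi_i(w(u)_i),\qquad u'\mapsto\psi_i(A_{1i}^{-1}u')
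\]
on $U=\F_2^3$ has at least three nonzero vectors in its kernel. We can
therefore choose distinct nonzero $u,u'\in U$ with
\begin{equation}\label{eq:choice}
\psi_i(w(u)_i)=0,\qquad\psi_i(A_{1i}^{-1}u')=0 .
\end{equation}
Sorting the indices by the chosen pair $c=(u,u')$ partitions $I$ into at most
$42$ sets $I_c$. Put
\[
\theta_c(x)=\sum_{i\in I_c}\psi_i(x_i),\qquad
\tilde\theta_c=\theta_c+\theta_c\circ w\circ\ell .
\]
Each $\tilde\theta_c$ vanishes on $w(F)$. Since $\psi\circ w=0$, we have
$\psi=\sum_c\tilde\theta_c$.

\subparagraph{Step 2 (One piece).}
Fix $c=(u,u')$, and let $\tau_u$ be translation by $u$ on $U$. We show that
$T(\tau_u,\tilde\theta_c)$ has cost at most $2$.

For a linear functional $\chi$ on $V$ with $\chi(w(u))=0$, consider the group
\[
R(\chi)=\big\{x\mapsto x+a(z(x))\,\chi(x)\,w(u)\ :\ a:U'\to\F_2\big\}.
\]
Maps $x\mapsto x+f(x)w(u)$ with $f$ invariant under translation by $w(u)$
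compose by adding the functions $f$. So the groups $R(\chi)$ commute with one
another, and $R(\chi+\chi')\le R(\chi)R(\chi')$. If $\chi$ is a function of
$\ell$, then $R(\chi)\le\Sym(U)[z]$ has cost at most $1$.

Choose a linear functional $\varphi$ on $F$ with $\varphi(u)=0$ and
$\varphi(u')=1$. Define a linear map $h$ of $V$ by
\[
(hx)_i=x_i+\psi_i(x_i)A_{1i}^{-1}u'\quad(i\in I_c),\qquad
(hx)_i=x_i\quad(i\notin I_c).
\]
By \eqref{eq:choice}, $h$ is an involution in $\cS$, it fixes $w(u)$, and
$\theta_c(w(u))=0$. Moreover $\ell(hx)=\ell(x)+\theta_c(x)u'$, so $z\circ h=z$
and
\[
h\,R(\varphi\circ\ell)\,h^{-1}=R(\varphi\circ\ell+\theta_c).
\]
This group thus has cost at most $1$. The functional
$\chi'=(\varphi+\theta_c\circ w)\circ\ell$ vanishes at $w(u)$ and is a function
of $\ell$, so $R(\chi')$ also has cost at most $1$. Since
$(\varphi\circ\ell+\theta_c)+\chi'=\tilde\theta_c$, the group
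$R(\tilde\theta_c)=T(\tau_u,\tilde\theta_c)$ has cost at most $2$.

\subparagraph{Step 3 (Adding the pieces).}
By Lemma \ref{lem:one}, each $\Alt(U)[z,\tilde\theta_c]$ has cost at most $C$.
Fix a nontrivial translation $\tau$ of $U$. It is a product of four
transpositions, so $T(\tau,\tilde\theta_c)\le\Alt(U)[z,\tilde\theta_c]$. The
groups $T(\tau,\tilde\theta_c)$ commute, there are at most $42$ of them, and
their product contains $T(\tau,\psi)$. Hence $T(\tau,\psi)$ has cost at most
$C$. A second application of Lemma \ref{lem:one} gives the same for
$\Alt(U)[z,\psi]$. \hfill$\square$

\paragraph{Proof of part (ii).}

\subparagraph{Step 1 (A fixed conjugate).}
Fix $\pi$ and put $\hat\rho=\pi^{-1}[\rho]\pi$. Divide the points $v$ moved by
$\hat\rho$ into \emph{cells} according to the value of $(z,y)$ at $\pi v$. Each
cell has $M_d$ points. By \eqref{eq:span}, a uniform element $g$ of
$\pi^{-1}Z_d\pi$ applies an independent uniform power of $\hat\rho$ on each
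cell.

Let $X\sim\mu$ be independent of $g$, and let $Y=gX$. For $1\le i\le t$, write
$X_{<i}=(X_1,\dots,X_{i-1})$, let $p_i$ be the conditional law of $X_i$ given
$X_{<i}$, and put $f_i=\sqrt{p_i}$. Call a cell \emph{vacant} if it contains no
entry of $X_{<i}$, and let $G_i$ be the subgroup of $\pi^{-1}Z_d\pi$ supported
on the vacant cells.

Condition on $X_{<i}$ and on the action of $g$ on the cells that are not
vacant. This determines $Y_{<i}$. The conditional law of $Y_i$ is the image of
$P_{G_i}p_i$ under a known permutation. Since conditioning reduces entropy,
\[
\sH(Y_i\mid Y_{<i})\ge\sH(X_i\mid X_{<i})+\E_X\,\Delta_{G_i}(p_i).
\]
The nontrivial orbits of $G_i$ on $V$ have three points. Summing over $i$ and
using the lower bound in Lemma \ref{lem:var}, we obtain
\begin{equation}\label{eq:fixedpi}
\Delta_{\pi^{-1}Z_d\pi}(\mu)\ \ge\ \frac13\sum_{i=1}^t\E_X
\sum_{v\text{ in a vacant cell}}\big(f_i(v)-f_i(\hat\rho v)\big)^2 .
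\end{equation}

\subparagraph{Step 2 (Averaging over $\pi$).}
Fix $i$ and $X_{<i}$, and let $W=V\setminus\{X_1,\dots,X_{i-1}\}$. Neither $W$
nor $f_i$ depends on $\pi$. For distinct $v,v'\in W$ and $j<i$, near
$3$-uniformity gives
\begin{align*}
\Prob_\pi(\hat\rho v=v')&\ge0.98\,\frac{3N/8}{N(N-1)},\\
\Prob_\pi(\hat\rho v=v',\ X_j\text{ lies in the cell of }v)
&\le1.02\,\frac{(3N/8)(M_d-2)}{N(N-1)(N-2)} .
\end{align*}
By \eqref{eq:room} and a union bound, the probability that $\hat\rho v=v'$ and
the cell of $v$ is vacant is at least
\[
\frac{3\,(0.98-1.02\cdot0.9)}{8(N-1)}\ge\frac1{50N}.
\]
Let $\bar f_i$ be the mean of $f_i$ over $W$, and let $u_W$ be the uniform law
on $W$. As $|W|\ge N/8$, the average over $\pi$ of the inner sum in
\eqref{eq:fixedpi} is at least
\[
\frac1{50N}\sum_{v,v'\in W}\big(f_i(v)-f_i(v')\big)^2
=\frac{|W|}{25N}\sum_{v\in W}\big(f_i(v)-\bar f_i\big)^2
\ge\frac{\KL(p_i\|u_W)}{200\,(2+\log N)} .
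\]
The last step is the upper bound in Lemma \ref{lem:var} for $\Sym(W)$. The
chain rule $D(\mu)=\sum_i\E_X\KL(p_i\|u_W)$ completes the proof.
\hfill$\square$

\section{Proof of main results}\label{sec:proofs}

Write $P=P_{\cS}$ and $P_*=P_{\Sym(V)}$. One round acts on laws by the matrix
$PA$. It preserves $u_t$, so $d_t(r)$ is nonincreasing in $r$. For $r\ge2$ we
have
\begin{equation}\label{eq:power}
(PA)^r-P_*=(PAP-P_*)^{r-1}A .
\end{equation}

\subsection{Proof of Theorem \ref{thm:general}}

If $t\le q^m/4$, let $d\ge0$ be minimal with $2^{b+d}\ge4t$. Then
$d\le(m-1)b$, and
\[
\frac{(t-1)(M_d-2)}{N-2}\le\frac{tM_d}{N}\le\frac34 .
\]
If $m=k$ and $N/4<t\le7N/8$, take $d=n-b$. Then $M_d=3$, and
$t-1\le0.9(N-2)$ because $N\ge64$. In both cases \eqref{eq:room} holds and
$2^d\le1+8t/q$.

Fix $x\in\Omega_t$. Let $\mu_s$ be the law of $\Pi_sx$, and put $D_s=D(\mu_s)$.
For $s\ge1$ the law $\mu_s$ is $\cS$-invariant. For all $s\ge0$,
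\[
D_s-D_{s+1}=\Delta_{\cS}(A\mu_s)=\Delta_{\cS'}(\mu_s)\ge0 .
\]
Let $\pi$ have the law of $\Pi_L$, so that $\E_\pi\,\pi\mu_s=\mu_{s+L}$. By
concavity of entropy,
\begin{align*}
\E_\pi\,\Delta_{\pi^{-1}Z_d\pi}(\mu_s)
&=\E_\pi\,\sH(P_{Z_d}\pi\mu_s)-\sH(\mu_s)\\
&\le\sH(P_{Z_d}\mu_{s+L})-\sH(\mu_s)
=\Delta_{Z_d}(\mu_{s+L})+D_s-D_{s+L}.
\end{align*}
Apply part (ii) of Proposition \ref{prop:cycles} to $\mu_s$ and part (i) to
$\mu_{s+L}$. This gives
\[
D_s\le Cn\Big(2^d\,(D_{s+L}-D_{s+L+1})+(D_s-D_{s+L})\Big).
\]
Sum over $s_0\le s<s_0+T$. The right side telescopes and $D_s$ is
nonincreasing, so
\[
T\,D_{s_0+T}\le Cn\,(2^d+L)\,D_{s_0}.
\]
Thus $D_s$ is at least halved every $O(n(L+t/q))$ rounds. Since $D_0\le nt$,
after $\lceil\log_2(nt/\eps^2)\rceil$ halvings it is at most $\eps^2$.
Pinsker's inequality finishes the proof. \hfill$\square$

\subsection{Three inputs}

To apply Theorem \ref{thm:general} we need a bound on $L$. Three inputs fall
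within the range studied in \cite{LPTV}, whose use of equality patterns we
follow. We prove the estimate in the operator form that we need.

\begin{lemma}\label{lem:three}
If $A$ is MDS and $b\ge b_0$, then $\|PAP-P_*\|\le N^{-1/40}$ on
$\ell^2(\Omega_3)$.
\end{lemma}

\begin{proof}
The square of this norm is the norm of the symmetric matrix $PA^{-1}PAP-P_*$,
which is at most its largest absolute column sum. So it suffices to show the
following: for $x\in\Omega_3$ and independent uniform $S,S',S''\in\cS$, the law
of $S''A^{-1}S'ASx$ is within $N^{-1/20}/2$ of $u_3$ in total variation.

\emph{Collisions.} Let $X=ASx$, and call a box \emph{good} if the three points
of $X$ have distinct values in it. The difference $\alpha$ of two given points
of $Sx$ has a fixed nonempty support, on which its entries are independent and
uniform in $F\setminus\{0\}$. For any $j\ge1$ given boxes, $A\alpha$ vanishes
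on all of them with probability at most $(q-1)^{-j}$. Indeed, the MDS property
makes this impossible if the support has size at most $j$. Otherwise, condition
on all but $j$ of the nonzero entries; at most one value of the remaining
entries works. If more than $k/6$ boxes are not good, some pair of points
agrees in more than $k/18$ boxes. This has probability at most
$3\cdot2^k(q-1)^{-k/18}$.

From now on, condition on a value of $X$ with at least $5k/6$ good boxes, and
put $Y=A^{-1}S'X$. The boxes of $S'X$ are independent. In a good box the triple
is uniform among distinct triples. Its density with respect to the uniform law
on $F^3$ is at most $2$. Each nontrivial character has mean of modulus at most
$6/q$ under it, because non-distinct triples have uniform measure at most
$3/q$.

\emph{A basis of invariant functions.} There are five equality patterns on
$F^3$, so the $\Sym(F)$-invariant functions form a space of dimension five. Let
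$\delta_{ij}$ and $\delta_{123}$ be the indicators that the indicated
coordinates are equal. An orthonormal basis under the uniform law consists of
$1$ and
\[
e_{ij}=\frac{q\delta_{ij}-1}{\sqrt{q-1}}\quad(i<j),\qquad
e_{123}=\frac{q^2\delta_{123}-q(\delta_{12}+\delta_{13}+\delta_{23})+2}
{\sqrt{(q-1)(q-2)}} .
\]
To see this, note that each of the four is the normalized sum of the characters
indexed by those $\xi\in F^3$ with $\xi_1+\xi_2+\xi_3=0$ whose support is
exactly the subscript. It follows that the Fourier coefficients of each have
absolute sum at most $q$, so its supremum norm is at most $q$. The displayed
formulas show that its $L^1$ norm is at most $3/\sqrt q$.

Products of these functions over the boxes form an orthonormal basis of the
$\cS$-invariant functions on $V^3$. The $\chi^2$ divergence of $S''Y$ from the
uniform law on $V^3$ is therefore $\sum_{e\neq1}(\E\,e(Y))^2$, where the sum
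runs over fewer than $5^k$ products. Let $e$ have $j\ge1$ nonconstant factors.
We claim that
\begin{equation}\label{eq:coef}
|\E\,e(Y)|\le6^kq^{-k/6}.
\end{equation}

Suppose that $j\le k/3$. The transpose of $A^{-1}$ is MDS, so each character
occurring in $e$ becomes a character of $S'X$ that is nontrivial in at least
$2k/3$ boxes. At least $k/2$ of them are good. Hence
$|\E\,e(Y)|\le q^{k/3}(6/q)^{k/2}$, which gives \eqref{eq:coef}.

Suppose that $j>k/3$. Let $j'$ be the smaller of $j$ and the number of good
boxes. Choose $j'$ of the nonconstant factors and $j'$ good boxes, and
condition on the other boxes of $S'X$. By the MDS property, the chosen boxes of
$Y$ are then a bijective image of the chosen boxes of $S'X$, so their density
is at most $2^{j'}$. Thus $|\E\,e(Y)|\le q^{j-j'}(6/\sqrt q)^{j'}$. Either
$j'=j>k/3$, or $j'\ge5k/6$ and $j-j'\le k/6$. In both cases \eqref{eq:coef}
follows.

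Finally, the uniform law on $V^3$ is within $3/N$ of $u_3$. The total variation
distance in question is therefore at most
\[
3\cdot2^k(q-1)^{-k/18}+14^kq^{-k/6}+3q^{-k}\le\big(Cq^{-1/18}\big)^k,
\]
which is at most $N^{-1/20}/2$ for $b\ge b_0$.
\end{proof}

\subsection{Proof of part 1 of Theorem \ref{thm:mds}}

\paragraph{Step 1 (The case $b\ge b_0$ and $t\le7N/8$).}
By Lemma \ref{lem:three} and \eqref{eq:power}, every entry of
$(PA)^{161}-P_*$ on $\Omega_3$ has modulus at most $N^{-4}$. So $\Pi_{161}$ is
nearly $3$-uniform, and Theorem \ref{thm:general} applies with $m=k$.

\paragraph{Step 2 (The case $b\ge b_0$ and $t>7N/8$).}
We give the eight-block argument of \cite{OAI} for the group $G=\Alt(V)$. It
uses the estimate of Liebeck and Shalev \cite[Theorem 2.6 and Corollary
2.7]{LS} that
\begin{equation}\label{eq:zeta}
\sum_{\sigma}(\dim\sigma)^{-1}=1+O(1/M),
\end{equation}
where the sum runs over the irreducible complex representations of $\Alt(M)$.

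By Step 1 there is $r_0=O(n^2N/q)$ with $d_{7N/8}(r_0)\le1/N$. Let $\nu$ be the
law of $\Pi_{r_0}$, and let $u_G$ be the uniform law on $G$. Split $V$ into
eight sets $B_i$ of equal size, and put $G_i=\Alt(B_i)$. Restriction identifies
the left cosets of $G_i$ with the injections from $V\setminus B_i$ to $V$. So
the image of $\nu$ in $G/G_i$ is within $1/N$ of uniform. In particular, the
cosets whose $\nu$-mass exceeds $2/[G:G_i]$ have total mass at most $2/N$.
Remove these cosets for all $i$. We obtain a measure $\nu'\le\nu$ of total mass
$\gamma\ge1-16/N$ that gives each left coset of each $G_i$ mass at most
$2/[G:G_i]$.

Take a nontrivial irreducible unitary representation of $G$, of dimension
$\mathsf d$, and two unit vectors $v,v'$ in it. Its restriction to
$G_1\times\dots\times G_8$ is an orthogonal sum of irreducibles
$\sigma_1\otimes\dots\otimes\sigma_8$, and each of these has a factor of
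dimension at most $\mathsf d^{1/8}$. Hence $v=v_1+\dots+v_8$ orthogonally,
where the span $E_i$ of $G_iv_i$ contains only irreducibles of $G_i$ of
dimension at most $\mathsf d^{1/8}$. Since $E_i$ is a quotient of the regular
representation of $G_i$, \eqref{eq:zeta} gives
\[
\dim E_i\le\sum_{\dim\sigma\le\mathsf d^{1/8}}(\dim\sigma)^2\le C\mathsf d^{3/8}.
\]
Let $Q_{g,i}$ be the orthogonal projection onto $gE_i$. It depends only on the
coset $gG_i$. By Schur's lemma, its uniform average is $(\dim E_i)/\mathsf d$
times the identity. By the Cauchy--Schwarz inequality,
\[
\Big|\sum_g\nu'(g)\langle gv,v'\rangle\Big|
\le\sum_{i=1}^8\Big(\sum_g\nu'(g)\|Q_{g,i}v'\|^2\Big)^{1/2}
\le C\mathsf d^{-5/16}\le\mathsf d^{-1/4}.
\]
The last inequality holds because $\mathsf d\ge N-1$ and $b\ge b_0$.

So the Fourier transform of $\nu'$ at this representation has operator norm at
most $\mathsf d^{-1/4}$. Plancherel's formula and \eqref{eq:zeta} give
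\[
\big\|(\nu')^{*6}-\gamma^6u_G\big\|_1^2
\le\sum\mathsf d^{2}\cdot\mathsf d^{-3}=O(1/N),
\]
where the sum runs over the nontrivial irreducibles of $G$. Therefore
\[
\|\nu^{*6}-u_G\|_1\le2(1-\gamma^6)+O(N^{-1/2})\le N^{-1/4}.
\]
Convolving $j$ times gives $\|\nu^{*6j}-u_G\|_1\le N^{-j/4}$. Since $G$ is
transitive on $\Omega_t$ for $t\le N-2$, we conclude that $d_t(r)\le\eps$ once
$r\ge6r_0\lceil4\log(1/\eps)/\log N\rceil$. For $t>7N/8$ this follows from
\eqref{eq:rounds}.

\paragraph{Step 3 (The case $3\le b<b_0$).}
Fix a nonzero $v\in F$. The vectors $A_{j2}^{-1}A_{j1}v$, $1\le j\le k$, are
nonzero. They are distinct, since otherwise a $2\times2$ block submatrix of $A$
would be singular. So $k<q$, and only finitely many triples $(b,k,A)$ remain.
By \eqref{eq:power}, it is enough to show for each of them that
$\|PAP-P_*\|<1$ on $\ell^2(\Omega_t)$. The convergence is then exponential, and
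we can enlarge $C$.

Let $G$ be the group generated by $\cS$ and $\cS'$. Apply Proposition
\ref{prop:cycles}(i) to the uniform law on a $G$-orbit in $\Omega_N$. Its gain
under $\cS'$ is zero, so it is $Z_{n-b}$-invariant. Since $\Sym(V)$ acts freely
on $\Omega_N$, this means that $Z_{n-b}\le G$.

In the coordinates $Ax$, call a set on which all boxes but one are fixed a
\emph{line}. By \eqref{eq:span}, $G$ contains a single three-cycle inside a
line in the first direction. Conjugating by $\cS'$ gives all three-cycles
inside all such lines. The same argument applies to the other block rows, and
so to the other directions. Alternating groups on two intersecting sets of size
at least three generate the alternating group of their union, so $G=\Alt(V)$.
The projections $P$ and $P_{\cS'}=A^{-1}PA$ thus have only the constants as
common fixed vectors, and
$\|PAP-P_*\|=\|P_{\cS'}P-P_*\|<1$. \hfill$\square$

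\subsection{Proof of parts 2 and 3 of Theorem \ref{thm:mds}}

For part 2 we use the doubling argument of Aldous and Diaconis \cite{AD}. Write
$\Pi_r=\pi'\pi$, where $\pi$ and $\pi'$ are independent networks with at least
$\lfloor r/2\rfloor$ rounds each. Up to conjugation by $A$, the inverse of
$\pi'$ is a network with the MDS layer $A^{-1}$. After enlarging $C$, part 1
shows that the laws $p$ of $\pi x$ and $p'$ of $(\pi')^{-1}x'$ are both within
$\eps/4$ of $u_t$. Hence
\[
\Prob(\Pi_rx=x')=\sum_{\omega\in\Omega_t}p(\omega)p'(\omega)
\ge\frac1{|\Omega_t|}\Big(\sum_{\omega\in\Omega_t}\min\{p(\omega),p'(\omega)\}\Big)^2
\ge\frac{1-\eps}{|\Omega_t|}.
\]
The bound on the advantage now follows as in \cite{Pat}. We may assume that the
algorithm is deterministic and makes exactly $t$ queries, none of which repeats
a known input--output pair. A possible transcript then occurs exactly when the
permutation maps a specified $x\in\Omega_t$ to a specified $x'\in\Omega_t$. Its
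probability under $\Pi_r$ is at least $1-\eps$ times its probability under a
uniform permutation, so the two laws of the transcript are within $\eps$.

For part 3, note that $q!\le(q/2)^q$ for $q\ge8$. As $k\ge2$, the tuple
$\Pi_rx$ takes at most $(q!)^{kr}\le(N/e)^{qr}$ values. On the other hand,
$|\Omega_t|\ge(N!)^{t/N}\ge(N/e)^t$. If $d_t(r)\le1/2$, then
$(N/e)^{qr-t}\ge1/2$. Since $N/e>2$ and $qr-t$ is an integer, $qr\ge t$.
\hfill$\square$

\subsection{Proof of Corollary \ref{cor:aes}}

Regard each column as one box of $mb$ bits, and let $\tilde P$ be the average
over $\Sym(F^m)^m$. The map $A'=\sR\sM\sR$ is MDS with respect to these larger
boxes, by the wide trail argument of Daemen and Rijmen \cite{DR}. Indeed, if
$x\neq0$, then some column of $\sR x$ is nonzero. This column and its image
under $\sM$ together have at least $m+1$ nonzero entries. The entries of the
former come from distinct columns of $x$, and those of the latter go to
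distinct columns of $A'x$. Lemma \ref{lem:three} therefore gives
$\|\tilde PA'\tilde P-P_*\|\le N^{-1/40}$ on $\ell^2(\Omega_3)$.

Next apply Lemma \ref{lem:three} inside one column. Its bound holds on all of
$\ell^2((F^m)^3)$, because every orbit of $\Sym(F^m)$ on triples is a quotient
of the set of distinct triples. Taking the tensor product over the $m$ columns
gives $\|P\sM P-\tilde P\|\le m\,q^{-m/40}$.

Since $\sR$ commutes with $P$, we have $(PA)^4=(P\sM P)A'(P\sM P)A'$. Hence, on
$\ell^2(\Omega_3)$,
\[
\|(PA)^4-P_*\|\le(2m+1)\,q^{-m/40}\le q^{-m/80}
\]
for $b\ge b_0$. As $N=q^{m^2}$, the choice $L=1280m$ gives
$\|(PA)^L-P_*\|\le N^{-4}$. So $\Pi_L$ is nearly $3$-uniform, and Theorem
\ref{thm:general} applies. \hfill$\square$

\appendix
\section{Appendix: Proof of Proposition \ref{prop:compare}}

\paragraph{Proof of (i) and (ii).}
If $G\le G'$, then $P_{G'}\mu=P_{G'}P_G\mu$, and averaging does not decrease
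entropy. The statement about conjugation is a relabelling of $\Omega$. This
proves (i).

If $G$ and $G'$ commute, so do $P_G$ and $P_{G'}$. The data processing
inequality then gives
\begin{equation}\label{eq:dp}
\Delta_G(P_{G'}\mu)=\KL(P_{G'}\mu\,\|\,P_{G'}P_G\mu)\le\Delta_G(\mu).
\end{equation}
Since $\Delta_{GG'}(\mu)=\Delta_{G'}(\mu)+\Delta_G(P_{G'}\mu)$, part (ii)
follows.

\paragraph{Proof of (iii).}
Put $c=4|\Gamma|^2(2+\log|\Gamma|)$.

\textbf{Step 1.} Suppose that $|J|=1$. Let $f=\sqrt\mu$ and
$\eta=\max_{i}\|f-P_{\Gamma_i}f\|$. Each $g\in\Gamma_1\cup\Gamma_2$ satisfies
$\|gf-f\|\le2\eta$. Every element of $\Gamma$ is a product of at most
$|\Gamma|$ such elements, so $\|f-P_\Gamma f\|\le2|\Gamma|\eta$. The two bounds
of Lemma \ref{lem:var} now give
\[
\Delta_\Gamma(\mu)\le c\,\eta^2
\le c\big(\Delta_{\Gamma_1}(\mu)+\Delta_{\Gamma_2}(\mu)\big).
\]

\textbf{Step 2.} For general $J$, fix an ordering of $J$. For a subgroup
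$G\le\Gamma$, let $G^{(j)}$ be its copy in the $j$-th factor, and let $G^{<j}$
be the product of its copies in the earlier factors. Averaging over one factor
at a time gives
\begin{equation}\label{eq:chain}
\Delta_{G^J}(\mu)=\sum_{j\in J}\Delta_{G^{(j)}}(P_{G^{<j}}\mu).
\end{equation}
Use \eqref{eq:chain} for $G=\Gamma$, and apply Step 1 to each term:
\[
\Delta_{\Gamma^J}(\mu)\le c\sum_{i=1}^2\sum_{j\in J}
\Delta_{\Gamma_i^{(j)}}(P_{\Gamma^{<j}}\mu).
\]
The group $\Gamma^{<j}$ commutes with $\Gamma_i^{(j)}$, and
$P_{\Gamma^{<j}}\mu=P_{\Gamma^{<j}}P_{\Gamma_i^{<j}}\mu$. By \eqref{eq:dp},
each summand is at most $\Delta_{\Gamma_i^{(j)}}(P_{\Gamma_i^{<j}}\mu)$.
Applying \eqref{eq:chain} with $G=\Gamma_i$ completes the proof.
\hfill$\square$

\end{document}
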